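\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\title{Tilings of the sphere by small congruent polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\tiling{\mathcal{T}}
\def\mX{\mathcal{X}}
\def\one{\mathbf{1}}
\def\per{\operatorname{per}}
\def\diam{\operatorname{diam}}

\begin{document}
\maketitle

\begin{abstract}
Ruziewicz asked in the Scottish Book whether the sphere can be tiled by congruent pieces of arbitrarily small diameter. We show that the answer is negative for $n$-gons, for every $n$. The tile may be non-convex and curvilinear, and the tiling need not be edge-to-edge. With no bound on the number of sides, we show that a polygon which tiles the sphere with $N$ copies has an angle $O(1/N)$, and that $N$ is bounded in terms of the largest number of neighbors of a tile. For all discs with rectifiable boundary, $N$ is bounded in terms of the isoperimetric ratio. The question with no restriction on the tile remains open.
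\end{abstract}

\section{Introduction}

The sphere can be cut into any number of congruent lunes, but lunes are long. In Problem 60 of the Scottish Book \cite{Scottish}, Ruziewicz asked whether it can be cut into congruent connected pieces of arbitrarily small diameter, with boundaries which are (a) polygons, (b) curves of finite length, or (c) sets of measure zero (see also \cite[C8]{CFG}).

Most of what is known comes from classifications. The edge-to-edge tilings by congruent triangles were studied by Sommerville and Davies, and classified by Ueno and Agaoka in 2002 \cite{UA}. Quadrilaterals and pentagons were settled in a long series of papers (see \cite{CLY4,CLY5}), and curvilinear triangles in 2026 \cite{JLWWY}. In these works at least three tiles meet at each corner, so the tile has at most five sides. Much less is known for tilings which are not edge-to-edge, even by triangles (see for example \cite{Dawson}).

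We make no assumption here on the way the tiles meet, and we allow mirror images. Suppose that $N\ge5$ copies of a topological disc $T$ tile the unit sphere. We prove the following.
\begin{itemize}
\item If $T$ is a curvilinear polygon with at most $n$ corners, then $\diam T\ge (10n^3)^{-2^n}$ (Theorem~\ref{thm:corners}).
\item If $T$ is any curvilinear polygon, then it has a positive angle which is at most $c/N$, for an absolute constant $c$ (Theorem~\ref{thm:angle}).
\item If $T$ is any polygon and each tile meets at most $k$ others, then $N$ is bounded in terms of $k$. Hence $N$ is bounded in terms of $(\diam T)^2/\operatorname{area}(T)$ (Theorem~\ref{thm:neighbors}).
\item If $\partial T$ is any curve of finite length $L$, then $N$ is bounded in terms of $L^2/\operatorname{area}(T)$ (Theorem~\ref{thm:length}).
\end{itemize}
The first statement settles the question for $n$-gons. We do not settle it for unrestricted tiles.

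The main idea comes from Rao's classification of the convex pentagons which tile the plane \cite{Rao}. All the corners of the tile are used equally often, so $(1,\ldots,1)$ lies in the cone spanned by the vertex types. Rao deduces that there is always a further vertex type in an explicit finite set, even when some angles can be arbitrarily small, and he obtains a recursion of bounded depth. (A similar recursion was used by Skarke for weight systems \cite{Skarke}.) On the sphere, we show that this recursion can only stop at a vertex where many angles are comparable to the area of the tile. A small tile cannot form such a vertex.

In Section~\ref{sec:types}, we fix the notations, and we show that all the angles of the tile but five cancel in pairs. Section~\ref{sec:recursion} contains the recursion and the first two theorems. The last two sections obtain finitely many vertex types by other means: combinatorics on words in Section~\ref{sec:words}, and a limit curve in Section~\ref{sec:length}.

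\section{Vertex types}\label{sec:types}

A \emph{disc} is a subset of the unit sphere which is homeomorphic to a closed Euclidean disc. All our discs have a boundary of finite length. A \emph{tiling} by a disc $T$ is a finite set $\tiling$ of \emph{tiles} which cover the sphere and have disjoint interiors, together with an isometry $h_P$ such that $P=h_P(T)$ for each $P\in\tiling$. We write $N=|\tiling|$, and we always suppose that $N\ge5$. The area of $T$ is $A=4\pi/N$.

A \emph{vertex} is a point which belongs to at least three tiles. Three tiles have at most two common points, since $K_{3,3}$ is not planar. Thus a tile which meets at most $k$ other tiles contains at most $k^2$ vertices. Any other point of $\partial P$ belongs to exactly one tile $Q\ne P$, and $Q$ is locally constant along $\partial P$. If $P$ had fewer than two vertices, we would get $\partial P=\partial Q$ and $N=2$. So the vertices cut the boundaries of the tiles into finitely many arcs, the \emph{edges}, and each edge is common to two tiles.

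A \emph{curvilinear polygon} is a disc bounded by finitely many regular closed $C^2$ arcs. It is a \emph{polygon} if these arcs are geodesic. At each boundary point it has an interior angle $\alpha\pi$ with $0\le\alpha\le2$, and the point is a \emph{corner} if $\alpha\ne1$. Note that a corner of a tile is not always a vertex.

Until the end of this section, $T$ is a curvilinear polygon whose corners have angles $\alpha_1\pi,\ldots,\alpha_n\pi$. The angles of the tiles at any point of an edge add up to $2\pi$. If we add the Gauss--Bonnet formulas of all the tiles, the geodesic curvatures cancel along the edges, and we get
\begin{equation}\label{eq:gb}
\sum_{i=1}^n(1-\alpha_i)=2-\frac4N.
\end{equation}

\paragraph{Groups.}
Let $I\subseteq\{1,\ldots,n\}$. The \emph{weight} of a subset of $\tiling\times I$ is the sum of the $\alpha_i$ over its elements $(P,i)$. A \emph{grouping} of $I$ is a partition of $\tiling\times I$ into \emph{groups} of weight $0$, $1$ or $2$.

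The \emph{natural grouping} of $\{1,\ldots,n\}$ puts together the corners which lie at the same point $s$. The weight of this group is $2$ minus the number of tiles which contain $s$ and have no corner there.

Choose a maximal family of disjoint pairs $\{i,j\}$ with $\alpha_i+\alpha_j=2$. The indices which are in no pair are \emph{essential}.

\begin{lemma}\label{lem:five}
The set of essential indices has a grouping, and it has at most five elements.
\end{lemma}
\begin{proof}
We start from the natural grouping, in which every group of weight $2$ has at least two elements. For each tile $P$ and each chosen pair $\{i,j\}$, we delete $(P,i)$ and $(P,j)$ while keeping this property. Suppose that $\alpha_i<1<\alpha_j$, and let $G$ and $G'$ be the current groups of $(P,i)$ and $(P,j)$. The weight of $G'$ is $2$. If $G=G'$, the deletion leaves a group of weight $0$, or nothing. Otherwise we merge $G$ and $G'$, and then delete the two elements. The new group has the weight of $G$, and at least as many elements as $G$.

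We end with a grouping of the essential indices. A group of weight $1$ has at least two elements, since no $\alpha_i$ is $1$. A group of weight $2$ has at least three, by maximality of the family of pairs. So the sum of the $1-\alpha_i$ over a group $G$, which is $|G|$ minus its weight, is at least $|G|/3$. The pairs contribute nothing to (\ref{eq:gb}). If there are $e$ essential indices, we obtain $Ne/3\le 2N-4$, and $e\le5$.
\end{proof}

\paragraph{Balanced systems.}
Let $\one=(1,\ldots,1)\in\mathbb{R}^d$. A \emph{balanced system} of dimension $d\ge1$ and \emph{excess} $a>0$ is a vector $\alpha\in\,]0,2]^d$ with a finite set $\mX\subset\mathbb{N}^d$, such that:
\begin{itemize}
\item $v\cdot\alpha=2$ for every $v\in\mX$,
\item $\one$ is a linear combination of $\mX$ with non-negative coefficients,
\item $\one\cdot\alpha-a$ is an integer.
\end{itemize}
The second condition plays the role of the good sets of \cite{Rao}.

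Consider a grouping of all the indices, or of the essential ones. We keep only the indices with $\alpha_i>0$. The \emph{type} of a group of weight $w\in\{1,2\}$ is $2/w$ times the vector which counts the occurrences of each index in the group. Every index occurs $N$ times in total. By (\ref{eq:gb}), the types form a balanced system of excess $4/N=A/\pi$. Its dimension is not zero, since $4/N$ is not an integer.

\section{Search for a sharp vertex}\label{sec:recursion}

Both theorems of this section follow from the next lemma. For integers $d\ge1$ and $M\ge0$, let
$$C(d,M)=\big(2(M+1)d^2\big)^{2^d}.$$

\begin{lemma}\label{lem:rec}
Let $(\alpha,\mX)$ be a balanced system of dimension $d$ and excess $a$, and let $C\ge C(d,M)$. Say that $i$ is \emph{sharp} if $\alpha_i\le Ca$. Then there is a $v\in\mX$ such that
$$\sum_{i\text{ sharp}}v_i>M\sum_{i\text{ not sharp}}v_i.$$
\end{lemma}
\begin{proof}
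Write $|v|=\sum_iv_i$, and suppose on the contrary that
\begin{equation}\label{eq:hyp}
|v|\le(M+1)\sum_{i\text{ not sharp}}v_i\qquad\text{for every }v\in\mX.
\end{equation}
Then some index is not sharp, and so $Ca<2$. Let $E=2(M+1)d$, $\Delta_0=d$ and $\Delta_{j+1}=E\Delta_j^2$. We have $E\Delta_j=(Ed)^{2^j}$. Thus $2\Delta_j\le C$ and $a\Delta_j<1$ for every $j\le d$.

We construct linearly independent vectors $v^1,v^2,\ldots$ in $\mX$ with $d\,|v^1|\cdots|v^j|\le\Delta_j$. Suppose that $j$ vectors are known, with $0\le j\le d$. Let $b$ be the integer $\one\cdot\alpha-a$, and consider the polytope
$$\mathfrak{P}=\{\beta\in[0,2]^d:\ \one\cdot\beta\ge b,\quad v^1\cdot\beta=\cdots=v^j\cdot\beta=2\}.$$
By Cramer's rule and Hadamard's inequality, the coordinates of each extreme point of $\mathfrak{P}$ are rational, with a common denominator at most $\Delta_j$. Call an extreme point $\beta$ \emph{flat} if $\one\cdot\beta=b$. The other ones satisfy $\one\cdot\beta\ge b+1/\Delta_j$.

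Write $\alpha\in\mathfrak{P}$ as a convex combination of extreme points. The coefficients of those which are not flat add up to at most $a\Delta_j<1$. In particular there is a flat extreme point. Let $S$ be the set of indices $i$ such that $\beta_i>0$ for some flat extreme point $\beta$. If $i\notin S$, then $\alpha_i\le2a\Delta_j\le Ca$. So $S$ contains all the indices which are not sharp. By taking the average of $d$ flat extreme points (with repetitions), we obtain a $\beta\in\mathfrak{P}$ such that
$$\one\cdot\beta=b\qquad\text{and}\qquad\beta_i\ge\frac1{d\Delta_j}\quad\text{for every }i\in S.$$

We have $\one\cdot(\alpha-\beta)=a>0$, and $\one$ is in the cone spanned by $\mX$. Hence there is a $v\in\mX$ with $v\cdot(\alpha-\beta)>0$. This vector is not in the span of $v^1,\ldots,v^j$, which are orthogonal to $\alpha-\beta$. Moreover $v\cdot\beta<2$, so $\sum_{i\in S}v_i<2d\Delta_j$, and $|v|\le E\Delta_j$ by (\ref{eq:hyp}). We can take $v^{j+1}=v$.

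After the step $j=d$ we have $d+1$ independent vectors in $\mathbb{R}^d$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:angle}
A curvilinear polygon which tiles the sphere with $N\ge5$ copies has an angle $\theta$ with $0<\theta\le50^{32}\cdot4\pi/N$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:five}, the positive essential angles give a balanced system of dimension at most $5$ and excess $4/N$. By Lemma~\ref{lem:rec} with $M=0$ and $C=C(5,0)=50^{32}$, one of them is sharp.
\end{proof}

The lunes show that the order $1/N$ is optimal.

\paragraph{Rotating a tile.}
A sharp corner can be the tip of a tiny spike, and it says nothing by itself about the diameter. We need two copies of this corner at the same point. We use the chord theorem of Hopf \cite{Hopf}: if a compact connected set $Z\subset\mathbb{R}^2$ is disjoint from its translate $Z+t$, then it is disjoint from $Z+kt$ for every integer $k\ge1$.

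\begin{proposition}\label{prop:rot}
Let $P$ be a disc of area $A$ and diameter $\rho<\pi$, and let $g$ be a rotation of angle $\theta>0$ around a point $s\in\partial P$. If $P$ and $g(P)$ have disjoint interiors, then $A\le\theta\rho^2/2$.
\end{proposition}
\begin{proof}
The universal cover of the sphere minus $\{s,-s\}$ is the strip $\mathbb{R}\times\,]0,\pi[$, where the first coordinate is the longitude and the second one is the distance $y$ to $s$. The interior of $P$ lifts homeomorphically to a connected open set $U$, which is disjoint from $U+(\theta,0)$. Any two points of $U$ are joined by an arc in $U$. By the chord theorem, they cannot differ by $(k\theta,0)$ with $k\ge1$. So each horizontal line meets $U$ in a set of measure at most $\theta$, and $A\le\theta\int_0^\rho\sin y\,dy\le\theta\rho^2/2$.
\end{proof}

\begin{theorem}\label{thm:corners}
A curvilinear polygon with at most $n\ge1$ corners which tiles the sphere has diameter at least $(10n^3)^{-2^n}$.
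\end{theorem}
\begin{proof}
Let $C=(10n^3)^{2^n}$, and suppose that the diameter is $\rho<1/C$. Then $2nC\rho^2<1$. Since $A\le\pi\rho^2$, we have $N\ge5$ and $CA<\pi/(2n)$.

We apply Lemma~\ref{lem:rec} to the natural grouping, with $M=4n$. This is possible since $C\ge C(d,4n)$ for $d\le n$. We obtain a point $s$ at which there are $p$ corners of angle in $]0,CA]$ and $q$ corners of larger angle, with $p>4nq$. The tiles with a positive angle at $s$ cut the tangent plane into sectors. There are $p$ sharp sectors, $q$ sectors which come from the other corners, and at most one half-plane.

We claim that $2n+1$ consecutive sectors are sharp. If $q=0$, the sharp sectors are consecutive and their total angle is at least $\pi$, so $p>2n$. If $q\ge1$, they form at most $q+1\le2q$ runs, and one run has more than $2n$ sectors.

Among these $2n+1$ tiles there are two, $P$ and $Q$, such that $h_P$ and $h_Q$ send the same corner of $T$ to $s$ and have the same orientation. Then $h_Qh_P^{-1}$ is a rotation around $s$. It sends the sector of $P$ to the sector of $Q$, so its angle satisfies $0<\theta\le2nCA$. Proposition~\ref{prop:rot} gives $A\le nC\rho^2A<A$, a contradiction.
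\end{proof}

\section{Polygons with few neighbors}\label{sec:words}

In this section the sides are geodesic, and their number is arbitrary.

\begin{theorem}\label{thm:neighbors}
There is a function $f$ such that, if each tile of a tiling by a polygon meets at most $k$ other tiles, then $N\le f(k)$. In particular, $N$ is bounded in terms of $(\diam T)^2/A$.
\end{theorem}

The second statement follows from the first one, since the tiles which meet a given tile lie in a ball of radius $2\diam T$. For the first one, we show that boundedly many different angles occur at the vertices. As is usual for polyominoes (see \cite{BN}), we code the boundary of the tile by a word.

\paragraph{Periods and matches.}
Let $\per(w)\le|w|$ be the least period of a non-empty word $w$. By the theorem of Fine and Wilf \cite{FW}, a word with periods $p$ and $q$ and length at least $p+q$ has period $\gcd(p,q)$. We use two consequences.
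\begin{itemize}
\item[(P1)] If $\per(w)=p$, every factor of $w$ of length at least $2p$ has least period $p$.
\item[(P2)] If $\per(w)\ge r\ge2$, then $w$ has a factor $u$ with $\per(u)\ge r$ and $r\le|u|\le2r$.
\end{itemize}
For (P1), a smaller period of the factor would give a period which properly divides $p$, and this would be a period of $w$. For (P2), take a shortest factor $u$ with $\per(u)\ge r$. Removing its first letter, or its last one, gives two words of least periods $p,q<r$. If $|u|>2r$, then (P1) applied to their common part gives $p=q$, and $u$ has period $p$, which is false.

A \emph{match} between two words $G$ and $G'$ is a pair of occurrences of the same non-empty word, one in $G$ and one in $G'$. It is \emph{maximal} if it cannot be extended by a letter on either side.

\begin{proposition}\label{prop:matches}
Let $r\ge2$. Suppose that $G$ and $G'$ are both cut into at most $m$ pieces, and that each piece has length at most $Kr$ or least period less than $r$. Then the number of maximal matches between $G$ and $G'$ of least period at least $r$ is bounded in terms of $m$ and $K$.
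\end{proposition}
\begin{proof}
Such a match contains a factor $u$ as in (P2), and $u$ is not inside a piece of least period less than $r$. So, in both words, $u$ lies within distance $(K+2)r$ of an end of a piece. Let $\ell=\lceil r/2\rceil$. Divide the positions of $G$ into consecutive intervals of length $\ell$, and those of $G'$ into consecutive intervals of length $\lceil\ell/2\rceil$. In $G$, the factor $u$ contains a full interval $I$ of the first division. The image of $I$ in $G'$ starts in an interval $J$ of the second division. The number of possible pairs $(I,J)$ is bounded in terms of $m$ and $K$. We show that at most two matches give the same pair.

Suppose that there are at least two. Their images of $I$ differ by a shift $q$ with $0<q<\ell/2$, so the word on $I$ has period $q$. Let $R$ be the maximal interval of $G$ of period $q$ which contains $I$. Any two images of $I$ which start in $J$ overlap in more than $q$ letters. Thus they all lie in the same maximal interval $R'$ of $G'$ of period $q$. A match of least period at least $r>q$ goes beyond the left end or the right end of $R$. The period breaks at the same place in its two occurrences, so the match sends this end of $R$ to the corresponding end of $R'$. This determines the match.
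\end{proof}

A \emph{row} is a word which is cut into non-empty factors, called its \emph{blocks}.

\begin{lemma}\label{lem:rows}
Consider a finite family of rows, each with at most $m$ blocks, which carry at most four different words. Suppose that every block of length at least $2$ forms a maximal match with some block of some row, its \emph{mate}. Then the number of different letters in the blocks of length $1$ is bounded in terms of $m$.
\end{lemma}
\begin{proof}
A word is \emph{$r$-tame} if it can be cut into at most $m$ pieces of least period at most $r$. It is \emph{$r$-small} if it can be cut into at most $m+4$ pieces of least period less than $r$. Both properties pass to factors.

Let $K=2m+11$ and $r\ge2$. For an $r$-tame word $G$, we fix such pieces and we define a word $G^r$ as follows. From each piece of least period exactly $r$ and of length more than $Kr$, we remove whole periods until its length is in $](K-1)r,Kr]$. Then $G^r$ satisfies the hypothesis of Proposition~\ref{prop:matches}. By (P1), an $r$-small factor of $G$, together with its two neighboring letters, has at most $(K-2)r$ letters in a piece of least period $r$. Hence:
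\begin{itemize}
\item[$(*)$] every occurrence of an $r$-small word in $G$ has a copy in $G^r$ with the same neighboring letters, and this copy is a prefix (resp. a suffix) if the occurrence is one.
\end{itemize}

\emph{The procedure.}
A \emph{segment} is a non-empty union of consecutive blocks of a row. Its \emph{type} is its word together with its number of blocks. We keep a set of disjoint \emph{active} segments, which are at first the rows. At step $t$, let $r_t\ge1$ be the least integer such that all the active segments are $r_t$-tame. If $r_t=1$, we stop. Otherwise we choose an active type $(G,j)$ such that $G$ is not $(r_t-1)$-tame. Each active segment of this type has a block of least period at least $r_t$. From each of these segments we remove one or more such blocks, as explained below, and we replace the segment by the maximal segments which are left. Note that $r_t$ is non-increasing.

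We claim that the number of new types can be bounded in terms of $m$, $t$ and the number of types seen so far. In the next three paragraphs, ``bounded'' has this meaning.

Let $r=r_t$, and fix an active segment of type $(G,j)$. Let $B$ be one of its blocks with $\per(B)\ge r$. The mate of $B$ is still in an active segment, or it was removed at an earlier step. In both cases there is a step $s(B)\le t$ such that $\per(B)\ge r_{s(B)}$, and such that the mate lies in a segment which was active at step $s(B)$. The word $G_B$ of that segment is $r_{s(B)}$-tame. The block and its mate form a maximal match between $G$ and $G_B$, and there are boundedly many possibilities for $(s(B),G_B)$.

Suppose first that $r'=r_{s(B)}>r$ for some such block $B$. We remove only $B$. Since $G$ is $r$-tame, $B$ is $r'$-small. By $(*)$, it is part of a maximal match between $G$ and $(G_B)^{r'}$, with the same ends in $G$. By Proposition~\ref{prop:matches} with $r'$, there are boundedly many possible positions for $B$ in $G$. So there are boundedly many possible words for the segments which are left.

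Suppose now that $r_{s(B)}=r$ for all the blocks with $\per(B)\ge r$. We remove all of them. Let $S$ be a segment which is left, between two removed blocks $B_1$ and $B_2$. Let $U_1$ be the shortest suffix of $B_1$, and $U_2$ the shortest prefix of $B_2$, of least period at least $r$. Each $U_i$ consists of a letter and a word of least period less than $r$. Thus $U_1SU_2$ is $r$-small, and it has a copy in $G^r$ by $(*)$. The suffix $U_1$ of the mate of $B_1$ has a copy in $(G_{B_1})^r$, also by $(*)$. These two copies of $U_1$ form a match which cannot be extended to the right. So the copy of $S$ starts just after a maximal match between $G^r$ and $(G_{B_1})^r$ of least period at least $r$. By Proposition~\ref{prop:matches}, there are boundedly many possibilities for its first position. The same holds for its last position. If $B_1$ or $B_2$ does not exist, we omit $U_1$ or $U_2$, and the corresponding position is an end of $G^r$. So there are boundedly many possible words for $S$, and the claim is proved.

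\emph{Termination.}
Let $n_i(t)$ be the number of active types with $i$ blocks at step $t$. By the claim and by induction, $n_i(t)$ is bounded by a function of $m$ and $t$. At each step one type disappears, and the new types have fewer blocks. So $(n_m(t),\ldots,n_1(t))$ decreases strictly in the lexicographic order. The finite sequences of vectors with these two properties form a finitely branching tree, which depends only on $m$ and has no infinite branch. By K\H{o}nig's lemma this tree is finite. Hence the number of active types at the end is bounded in terms of $m$.

At the end, each active word is $1$-tame, so it has at most $m$ different letters. No block of length $1$ has been removed, and the lemma follows.
\end{proof}

\paragraph{Rows of a tiling.}
We now prove Theorem~\ref{thm:neighbors}. Starting from a fixed corner, we read the corners and the sides of $T$ alternately. We write the letter $1-\alpha$ for a corner of angle $\alpha\pi$, and the length of the side for a side, in two disjoint alphabets. This gives a word $W$. We get three other words by reversing $W$, by changing the signs of its corner letters, or by doing both. Each tile $P$ will give four rows, one on each word. We identify their letters with the corners and sides of $P$ through $h_P$.

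A corner of $P$ is \emph{shared} if it is not a vertex. It is then a corner of exactly one other tile, with the opposite letter. A side of $P$ is \emph{shared} if it is also a side of another tile. This is the case if it contains no vertex. So at most $3k^2$ letters of $P$ are not shared, and at least one is not. We make a block of each of them.

The shared letters form at most $3k^2$ runs around $P$. Two consecutive shared letters are shared with the same tile. So each run of $P$ is also a run of a tile $Q$, with opposite corner letters. This agreement stops at both ends of the run. Indeed, if the run ends with a corner, the next sides of $P$ and $Q$ start in the same direction and are not equal, so they have different lengths. If it ends with a side, the next corners lie at a vertex, so their angles add up to less than $2\pi$, and their letters are not opposite.

We cut the run at the places where $W$ starts on $P$ and on $Q$, which gives at most three blocks. In each of the four rows of $P$, such a block forms a maximal match with the corresponding block in one of the four rows of $Q$. (At a cut, one of the two rows ends.) Thus Lemma~\ref{lem:rows} applies with $m=12k^2$. Let $\tau_1,\ldots,\tau_d>0$ be the absolute values of the letters of the corners which lie at vertices. The lemma shows that $d$ is bounded in terms of $k$.

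For a vertex $s$, define $w_s\in\mathbb{Z}^d$ as follows: its $i$-th coordinate is the number of corners at $s$ with letter $\tau_i$, minus the number with letter $-\tau_i$. Its $\ell^1$ norm is at most $k+1$. Moreover $w_s\cdot\tau$ is an integer, namely the number of tiles at $s$ minus $2$. Define $w_T\in\mathbb{Z}^d$ in the same way from the corners of $T$. The shared corners cancel in pairs, so by (\ref{eq:gb})
$$\sum_sw_s=Nw_T\qquad\text{and}\qquad\sum_sw_s\cdot\tau=2N-4.$$
Thus $w_T$ is in the span of the $w_s$, and $w_T\cdot\tau=2-4/N$. Choose a basis of this span among the $w_s$. By Cramer's rule, there is an integer $q$ with $1\le q\le(k+1)^d$ such that $qw_T$ is an integer combination of this basis. Then $4q/N$ is an integer, and $N\le4(k+1)^d$. This proves Theorem~\ref{thm:neighbors}.

\section{Boundaries of finite length}\label{sec:length}

We turn to case (b) of the problem, where the tile need not have angles.

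\begin{theorem}\label{thm:length}
There is a function $f$ such that, if a disc of perimeter $L$ tiles the sphere with $N$ copies and $L^2\le KA$, then $N\le f(K)$.
\end{theorem}

Suppose that there is a sequence of such tilings, with $K$ fixed and $N\to\infty$. We magnify each sphere by $1/L$. The tiles now have perimeter $1$ and area at least $1/K$, and the radius of the sphere tends to infinity. Each $o(1)$ below is uniform over the tiling.

A ball of radius $1$ meets boundedly many tiles. So there is an integer $D$, independent of $N$, such that it contains at most $D$ vertices and meets at most $D$ edges. In particular there are at most $DN$ edges. Let $\delta=1/D$. An edge is \emph{short} if its diameter is less than $\delta$, and \emph{long} otherwise. A \emph{cluster} is a connected component of the graph formed by all the vertices and the short edges. A tree with $D$ short edges would put $D+1$ vertices in a ball of radius $1$. So each cluster lies in such a ball, and it meets at most $D$ edges. The clusters will play the role of the vertices.

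\paragraph{Contacts.}
We take normal coordinates around a point of $T$. In these coordinates, an arclength parametrization of $\partial T$ is a $1$-periodic map $\gamma_N:\mathbb{R}\to\mathbb{C}$. Along a subsequence, $\gamma_N$ converges uniformly to a $1$-Lipschitz curve $\gamma$, which need not be simple.

A \emph{contact} is a triple $(I,\sigma,g)$ such that $\gamma=g\circ\gamma\circ\sigma$ on $I$, where:
\begin{itemize}
\item $I\subseteq[0,2]$ is a closed interval, possibly a point,
\item $\sigma(t)=c+\varepsilon t$, with $c\in[0,1]$ and $\varepsilon=\pm1$,
\item $g$ is an isometry of $\mathbb{C}$ which preserves the orientation if and only if $\varepsilon=-1$.
\end{itemize}
An edge between $P$ and $Q$ gives a relation of this form for $\gamma_N$, with $h_P^{-1}h_Q$ in place of $g$. Thus any sequence of edges with $N\to\infty$ has a subsequence which converges to a contact, and the isometries converge together with their derivatives.

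Let $\kappa(t)=\omega$ if $\gamma$ has the form $u\mapsto z+we^{i\omega u}$ near $t$, with $w\ne0$ and $0<|\omega|\le4/\delta$. Let $\kappa(t)=0$ otherwise. For a contact we have $\kappa\circ\sigma=-\kappa$ in the interior of $I$, and so $\int_I\kappa+\int_{\sigma(I)}\kappa=0$. By compactness, the corresponding sum for an edge is $o(1)$. Adding over all the edges gives $N\int_0^1\kappa=o(N)$. Hence $\int_0^1\kappa=0$, and
$$V(t)=\exp\Big(i\int_0^t\kappa\Big)$$
is $1$-periodic, with winding number $0$.

For a contact, the angle from $dg(V(\sigma(t)))$ to $V(t)$ has derivative $\kappa(t)+\kappa(\sigma(t))=0$ almost everywhere on $I$, so it is constant. We call it the \emph{angle} of the contact. The next proposition rests on the fact that a curve can slide along itself only on a line or a circle. A principle of this kind is used by Kenyon for tilings by translations \cite{Kenyon}.

\begin{proposition}\label{prop:contacts}
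The contacts with $\diam\gamma(I)\ge\delta$ have finitely many different angles.
\end{proposition}
\begin{proof}
Otherwise there are such contacts $(I_j,\sigma_j,g_j)$, with distinct angles and the same $\varepsilon$, which converge to a contact $(I,\sigma,g)$. Choose an open interval $J$, whose closure is in the interior of $I$, such that $\diam\gamma(J)>\delta/2$. We may assume that $J\subset I_j$ for all $j$. Since $\gamma$ is not constant on $J$, the map $\sigma_j$ determines $g_j$, and hence the angle. So we may assume that $\sigma_j(t)=\sigma(t+p_j)$, with $p_j\ne0$ and $p_j\to0$.

For $t\in J$ and $j$ large we have $\gamma(t+p_j)=gg_j^{-1}(\gamma(t))$, and $gg_j^{-1}$ preserves the orientation. Therefore there are $\lambda_j,\mu_j\in\mathbb{C}$ such that
$$\frac{\gamma(t+p_j)-\gamma(t)}{p_j}=\lambda_j\gamma(t)+\mu_j\qquad\text{and}\qquad|1+p_j\lambda_j|=1.$$
The left side has modulus at most $1$, and $\gamma$ is not constant on $J$, so $\lambda_j$ and $\mu_j$ are bounded. We integrate and pass to the limit along a subsequence. This gives $\gamma'=i\omega\gamma+\mu$ on $J$, with $\omega$ real.

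So, on $J$, the curve $\gamma$ runs at a constant non-zero speed along a line, or along a circle of radius more than $\delta/4$. As the speed is at most $1$, we have $|\omega|\le4/\delta$, and $\kappa=\omega$ on $J$. Thus $V$ makes a constant angle with $\gamma'$ on $J$. The same holds on $\sigma(J)$. Fix $t\in J$. For $j$ large, $\sigma_j(t)$ is in $\sigma(J)$, and $dg_j$ sends $\varepsilon\gamma'(\sigma_j(t))$ to $\gamma'(t)$. Hence the angle of the $j$-th contact does not depend on $j$, a contradiction.
\end{proof}

Let $F\subset\mathbb{R}/2\pi\mathbb{Z}$ be the finite set formed by these angles and their opposites.

\paragraph{Angles around a cluster.}
We put the vector $V(t)$ at the point $\gamma_N(t)$. Since the winding number is $0$, this extends to a continuous vector field without zero on $T$. Let $V_P$ be its image by $h_P$. For an oriented edge $e$ with $P$ on its left and $Q$ on its right, let $\varphi_e$ be the angle from $V_Q$ to $V_P$. It is a continuous function on $e$ with values in $\mathbb{R}/2\pi\mathbb{Z}$. Let $\Delta_e\in\mathbb{R}$ be its increment along $e$. For the reverse edge $\bar e$, we have $\varphi_{\bar e}=-\varphi_e$ and $\Delta_{\bar e}=\Delta_e$.

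Take a vector field $X$ on the sphere with only one zero, of index $2$, in the interior of a tile. The angle from $V_P$ to $X$ increases by $4\pi$ around this tile, and by $0$ around the others. Adding over the tiles, we get
\begin{equation}\label{eq:euler}
\sum_e\Delta_e=-4\pi,
\end{equation}
where each edge is counted once.

By compactness, $\Delta_e=o(1)$ for all the edges. By Proposition~\ref{prop:contacts}, for each long edge there is an $f_e\in F$ with $\varphi_e=f_e+o(1)$ on $e$, and $f_{\bar e}=-f_e$. Write the value of $\varphi_e$ at the origin of $e$ as $f_e+\eta_e$, where $\eta_e=o(1)$ is real. For $N$ large, we have $\Delta_e=-\eta_e-\eta_{\bar e}$.

For a cluster $Z$, let $O(Z)$ be the set of oriented long edges whose origin is in $Z$, and let
$$a_Z=\sum_{e\text{ short edge of }Z}\Delta_e-\sum_{e\in O(Z)}\eta_e.$$
Then $a_Z=o(1)$, and $\sum_Za_Z=-4\pi$ by (\ref{eq:euler}).

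At a vertex $s$, the angles $\varphi_e(s)$ of the edges with origin $s$ add up to $0$ modulo $2\pi$. We add these relations over the vertices of $Z$. The two orientations of a short edge $e$ contribute $-\Delta_e$ together, so
$$a_Z\equiv\sum_{e\in O(Z)}f_e\pmod{2\pi}.$$
The right side has at most $2D$ terms, so it lies in a finite set which does not depend on $N$. Since $a_Z=o(1)$, every $a_Z$ is zero when $N$ is large. This contradicts $\sum_Za_Z=-4\pi$, and proves Theorem~\ref{thm:length}.

\paragraph{Remaining cases.}
The area alone gives lower bounds of order $N^{-1/2}$ for the diameter and the perimeter of the tile. By Theorems~\ref{thm:neighbors} and~\ref{thm:length}, this order is not reached: as $N\to\infty$, we have $\sqrt N\diam T\to\infty$ uniformly over all polygons, and $\sqrt N\,L\to\infty$ uniformly over all discs.

If there are tilings by congruent polygons whose diameters tend to $0$, then the number of sides, the largest number of neighbors and the ratio $(\diam T)^2/A$ all tend to infinity, and the tiles have an angle $O(A)$. We cannot exclude such a sequence. Lemmas~\ref{lem:five} and~\ref{lem:rec} still give a group with many sharp corners. But this group may be merged from several points of the tiling, and then Proposition~\ref{prop:rot} does not apply.

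\end{document}
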